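\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\hG}{\widehat{\mathcal{G}}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\e}{\epsilon}

\title[Hofer completions]{Exotic spheres are invisible to the Hofer completion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

A good deal is known about recovering a manifold from symplectic data. Banyaga
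\cite{banyaga} showed that a closed symplectic manifold is determined, up to
rescaling the form, by the abstract group of its Hamiltonian diffeomorphisms.
Abouzaid \cite{abouzaid} showed that cotangent bundles can detect smooth
structures: if $\Sigma$ is a homotopy sphere of dimension $n=4k+1$ which bounds
no parallelizable manifold, then $T^*\Sigma$ is not symplectomorphic to
$T^*S^n$. See \cite{eks,alvarez} for extensions.

This paper is about the corresponding reconstruction problem in Hofer geometry.
The diameter, the quasi-isometry type and the asymptotic cones of the
Hamiltonian group depend only on its metric completion. Does the completion
still determine the symplectic manifold? We show that it does not. For a
cotangent bundle it depends only on the piecewise linear type of the base, so
that it is the same for $T^*\Sigma$ and $T^*S^n$. To our knowledge, no two
non-symplectomorphic cotangent bundles were known to have isometric completions.

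Let us fix the terminology. For a symplectic manifold $M$, let $\G(M)$ be the
group of isotopies generated by Hamiltonians $H\in C^\infty_c([0,1]\times M)$,
taken up to compactly supported homotopy through such isotopies with fixed
endpoints. This is the universal cover of $\Ham_c(M)$. Set
\[
\|f\|=\inf\int_0^1(\max H_t-\min H_t)\,dt,
\]
where $H$ runs over the Hamiltonians generating $f\in\G(M)$. This defines a
bi-invariant pseudo-metric $d$, whose quotient on $\Ham_c(M)$ is Hofer's metric
\cite{hofer,lalonde-mcduff}. The completion of $\Ham_c(M)$ is a group, the
\emph{Hofer completion}. We write $\hG(M)$ for the separated completion of
$\G(M)$. Two smooth manifolds are \emph{PL homeomorphic} if they can be smoothly
triangulated by the same simplicial complex.

\begin{theorem}\label{th:main}
Let $Q$ and $Q'$ be closed smooth manifolds which are PL homeomorphic. Then the
Hofer completions of $\Ham_c(T^*Q)$ and $\Ham_c(T^*Q')$ are isometrically
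isomorphic groups.
\end{theorem}

In particular the two Hamiltonian groups are at Gromov--Hausdorff distance zero.
By \cite{kirby-siebenmann}, the theorem applies to homeomorphic manifolds of
dimension $\geq5$ with $H^3(Q;\Z/2)=0$. This gives the first part of the next
statement. The second part is proved in section \ref{sec:family}.

\begin{corollary}\label{th:corollary}
For every homotopy sphere $\Sigma$ of dimension $n\geq5$, the Hofer completions
for $T^*\Sigma$ and $T^*S^n$ are isometrically isomorphic. There are also two
closed $17$-manifolds whose cotangent bundles are not even diffeomorphic, and
for which the same conclusion holds.
\end{corollary}

Generalized Dehn twists allow us to carry the phenomenon over to closed
symplectic manifolds.

\begin{theorem}\label{th:closed}
There are closed connected symplectic manifolds $M,M'$ of dimension $34$ which
are not diffeomorphic, but for which $\hG(M)$ and $\hG(M')$ are isometrically
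isomorphic.
\end{theorem}

Note that Theorem \ref{th:closed} concerns universal covers. For the Hofer
completions of $\Ham(M)$ and $\Ham(M')$ it says only that they are quotients of
one metric group by closed central subgroups. We do not know whether these
subgroups coincide, nor whether Theorem \ref{th:main} holds for all
homeomorphisms.

Hofer isometries induced by symplectomorphisms were studied by Lalonde and
Polterovich \cite{lalonde-polterovich}. The study of completions, mainly for the
spectral metric, was initiated by Humili\`ere \cite{humiliere}; see also
\cite{viterbo,hjl}. Guillermou and Viterbo \cite{guillermou-viterbo} relate
spectral completions for cotangent bundles to sheaves, which make no reference
to a smooth structure. That method gives no upper bounds for Hofer's metric.
Our upper bounds come from a telescoping argument of the kind used by Sikorav
\cite{sikorav} and by Burago, Ivanov and Polterovich \cite{bip}. The closed
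examples use commutators of a Dehn twist with cotangent lifts, which were
introduced by Dimitroglou Rizell and Evans \cite{dre}. They are distinguished by
Milnor's mechanism \cite{milnor} for changing torsion Pontryagin classes.

\section{An outline of the proof}

Consider a homotopy sphere first. There is a homeomorphism
$h:S^n\rightarrow\Sigma$ which is smooth except at one point, where it is a
cone. If $\Sigma$ is exotic the singular point cannot be removed. It can,
however, be pushed out of a coordinate ball along a tube of radius $\delta$.
This gives smooth approximations $h_\delta$ on the ball, with bi-Lipschitz
constants independent of $\delta$. Their cotangent lifts transport Hamiltonian
diffeomorphisms supported over the ball from $T^*S^n$ to $T^*\Sigma$.

Two such approximations differ by a map $g$ supported in a thin slab. We cannot
estimate its effect by deforming it to the identity inside the slab. Instead we
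put translates of $g$ side by side, and call their product $\Phi$. If $T$ is the
translation from one slab to the next, then $g$ agrees locally with the
commutator of $\Phi$ and $T$. Since $T$ has Hofer norm $O(\delta)$ on bounded
sets, $g$ has almost no effect in Hofer's metric. Hence the transported
diffeomorphisms converge as $\delta\rightarrow0$, and the limit does not
remember the tube.

Section \ref{sec:lifts} shows that local isomorphisms between completions can be
glued, with no loss in the metric. The telescoping argument is carried out in
section \ref{sec:slab}, in a form which applies to maps that are themselves
singular. This permits an induction over the strata of a PL homeomorphism, which
occupies section \ref{sec:proof}. The last two sections construct the examples.

\section{Lifts of homeomorphisms}\label{sec:lifts}

We write $e^A\in\G(M)$ for the time-one flow of $A\in C^\infty_c(M)$. For
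$a\leq0\leq b$, let $\hG(M)[a,b]$ be the closure of the set of classes generated
by Hamiltonians with values in $[a,b]$. The usual formula for the Hamiltonian of
a product gives
\begin{equation}\label{eq:product}
\hG(M)[a,b]\cdot\hG(M)[a',b']\subset\hG(M)[a+a',b+b'].
\end{equation}
The following three facts will be used repeatedly.

(a) Every $f\in\G(M)$ is generated by a Hamiltonian with values in some
$[a,b]\ni0$, where $b-a$ is as close to $\|f\|$ as we like. To see this, cut an
isotopy into short pieces and multiply these using the product formula. Hence a
homomorphism $\G(M)\rightarrow\hG(M')$ which respects all the bounds $[a,b]$ is
$1$-Lipschitz.

(b) Let $\Psi_u$, $0\leq u\leq1$, be a Hamiltonian isotopy of embeddings of a
neighbourhood of the support of $f$, starting at the inclusion. If its
Hamiltonian is bounded by $\eta$, then $d(\Psi_1f\Psi_1^{-1},f)\leq4\eta$. This
follows by cutting off the Hamiltonian and using bi-invariance.

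(c) Let $(\rho_j)$ be a locally finite partition of unity. The flow of $H$ from
time $t$ to $t+\e$ is at distance $O(\e^2)$ from $\prod_je^{\e\rho_jH_t}$. Hence
the class generated by $H$ is a limit of products of elements
$e^{\e\rho_jH_t}$.

We consider symplectic manifolds with projections $\pi:M\rightarrow Q$ and
$\pi':M'\rightarrow Q'$, and homeomorphisms $h:U\rightarrow U'$ between open
subsets of $Q$ and $Q'$. Here $\dim Q=n\geq1$, and we are always in one of two
situations:
\begin{itemize}
\item[(I)] $M$ and $M'$ are the cotangent bundles of $Q$ and $Q'$;
\item[(II)] $Q=Q'$, $h$ is the identity, and $\pi,\pi'$ are smooth fibre bundles
with closed connected fibres.
\end{itemize}
For an open set $V\subset Q$ we abbreviate $\G(\pi^{-1}V)$ to $\G(V)$. The groups
$\hG(V)$, and their counterparts $\hG'$ for $M'$, are defined in the same way.
Inclusions of open sets induce $1$-Lipschitz homomorphisms.

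\begin{defn}
A \emph{lift} of $h$ is a family of isometric isomorphisms
$\Theta_V:\hG(V)\rightarrow\hG'(hV)$, one for each open $V\subset U$, which are
compatible with inclusions and carry $\hG(V)[a,b]$ onto $\hG'(hV)[a,b]$. In case
(II) we also require $\Theta_V(e^{u\circ\pi})=e^{u\circ\pi'}$ for
$u\in C^\infty_c(V)$.
\end{defn}

Lifts can be restricted, composed and inverted. A symplectomorphism covering $h$
defines a lift by conjugation. In case (I), a diffeomorphism therefore has a
preferred lift, its \emph{cotangent lift}.

In case (I), choose Riemannian metrics, and let $\hG_R(V)$ be the closure of the
subgroup generated by Hamiltonians supported in $\{|p|<R\}$. A lift is
\emph{bounded by $C$} if it and its inverse map $\hG_R$ into $\hG_{CR}$, for all
$R$ and over all open sets. On $\R^n$ we always use the Euclidean metric. The
property of being \emph{locally bounded} does not depend on the metrics.

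\begin{proposition}\label{th:gluing}
Let $(U_i)$ be an open cover of $U$. Suppose that we are given lifts of the
$h|U_i$ which agree on overlaps. Then they are the restrictions of a unique lift
of $h$. If they are all bounded by $C$, so is that lift.
\end{proposition}

\begin{proof}
Uniqueness and the last statement follow from (c). To prove existence, fix an
open $V\subset U$. Choose a locally finite open cover $(W_j)$ of $V$ such that
the union of any two members which meet lies in some $U_i$. Let $(\rho_j)$ be a
subordinate partition of unity. Call $A\in C^\infty_c(\pi^{-1}V)$
\emph{elementary} if it is supported over some $W_j$. For such $A$, let
$\theta(A)\in\hG'(hV)$ be the image of $e^A$ under the given lifts. For an
arbitrary $H\in C^\infty_c(\pi^{-1}V)$ put
\[
E(H)=\prod_j\theta(\rho_jH),
\]
with the factors in a fixed order. The estimates below are uniform on
$C^\infty$-bounded sets of functions with support in a fixed compact set.

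\emph{Step 1: relations.} Let $[\,\cdot,\cdot\,]$ be the Poisson bracket, with
the sign for which the Campbell--Hausdorff formula holds. For elementary $A,B$
we have, up to errors $O(\e^3)$ in the metric,
\begin{equation}\label{eq:moves}
\begin{aligned}
\theta(\e A)\theta(\e B)&\approx\theta(\e B)\theta(\e A)\theta(\e^2[A,B]),\\
\theta(\e A)\theta(\e B)&\approx\theta(\e A+\e B)\theta(\tfrac12\e^2[A,B]).
\end{aligned}
\end{equation}
In the second line $A$ and $B$ must be supported over the same $W_j$. Indeed, if
the two members of the cover are disjoint, $\theta(\e A)$ and $\theta(\e B)$
commute. Otherwise the corresponding relations between flows hold over their
union, by Taylor expansion, and one of the given lifts can be applied to them.

Let $A_1,\dots,A_r$ be elementary, with $r$ bounded, and let $k=2$ or $3$. We
claim that
\begin{multline}\label{eq:word}
\e\sum_iA_i+\tfrac12\e^2\sum_{i<l}[A_i,A_l]=O(\e^k)\text{ in }C^\infty\\
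\Longrightarrow\quad\|\theta(\e A_1)\cdots\theta(\e A_r)\|=O(\e^k).
\end{multline}
Use \eqref{eq:moves} to split each factor into the $\theta(\e\rho_jA_i)$, to
sort these by $j$, and to merge those with the same $j$. The word becomes
$E(\e\sum A_i)$ times boundedly many factors $\theta(\e^2B)$; factors of the
latter kind commute with all others up to $O(\e^3)$. By assumption
$\sum A_i=O(\e)$, so all factors are now of second order. Repeating the process
turns the word into a single $E(S)$ with $S=O(\e^2)$. Each move preserves the
Campbell--Hausdorff sum of the word up to $O(\e^3)$. Thus $S=O(\e^k)$, which
proves \eqref{eq:word}.

\emph{Step 2: the homomorphism.} Given a time-dependent $H$, divide $[0,1]$ into
$N=2^l$ intervals of length $\e$, with midpoints $t_i$, and set
\[
\Theta(H)=\lim_{l\rightarrow\infty}E(\e H_{t_N})\cdots E(\e H_{t_1}).
\]
The limit exists, because by \eqref{eq:word} doubling $N$ changes each of the $N$
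factors by $O(\e^2)$. Concatenation of Hamiltonians goes over to multiplication.

Take a homotopy $H^s$ with fixed endpoints. The derivative of its flow in $s$ is
generated by a compactly supported function $K^s_t$ which vanishes for $t=0$ and
satisfies the zero curvature equation together with $H$. Divide the
$(s,t)$-square into $N^2$ small squares. Attach to each edge the element
$E(\e H)$ or $E(\e K)$, evaluated at its midpoint. For the word around one small
square, the Campbell--Hausdorff sum is $O(\e^3)$: the quadratic terms internal
to $E$ cancel between opposite edges, and what remains to second order is the
curvature. By \eqref{eq:word} and bi-invariance, the word around the whole square
has norm $O(\e)$.

The side $t=0$ contributes nothing. On the side $t=1$ the function $K$ is
locally constant. In case (I) it is therefore zero, and in case (II) the last
requirement on a lift gives $E(\e K)=1$. Hence $\Theta(H^0)=\Theta(H^1)$. We
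obtain a homomorphism $\G(V)\rightarrow\hG'(hV)$. By (c), it agrees with the
given lifts on classes supported over a single $U_i$.

\emph{Step 3: the metric.} We use Kolmogorov's covering trick in Ostrand's form
\cite{ostrand}: for any $r>n$ there are $r$ discrete families of open sets, each
refining $(W_j)$, such that any $n+1$ of the families cover $V$. Suppose that
$a\leq H\leq b$. Choose smooth functions $0\leq\chi_l\leq1$, compactly supported
in the union of the $l$-th family, such that $\sum\chi_l\geq r-n$ on the
projection of the support of $H$. Then $H$ is the sum of the functions
$H^{(l)}=\chi_lH/\sum_i\chi_i$, whose values lie in $[a,b]/(r-n)$.

Each $\e H^{(l)}_t$ is a finite sum of elementary functions, supported over
disjoint open sets. The images of these sets under $h$ are again disjoint. So
the product of the corresponding elements $\theta(\cdot)$ lies in
$\hG'(hV)[\e a/(r-n),\e b/(r-n)]$. Multiplying over $l$ gives $E(\e H_t)$ up to
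$O(\e^2)$, by \eqref{eq:word}. Using \eqref{eq:product} and letting
$\e\rightarrow0$, we find that
\[
\Theta(H)\in\hG'(hV)[\lambda a,\lambda b],\qquad\lambda=r/(r-n).
\]
Stopping an isotopy at time $1/\lambda$ shows that this set lies within
$(\lambda-1)(b-a)$ of $\hG'(hV)[a,b]$. Since $r$ is arbitrary,
$\Theta(H)\in\hG'(hV)[a,b]$.

By (a), our homomorphism extends to a $1$-Lipschitz map $\Theta_V$ on $\hG(V)$.
The same construction applies to the inverse lifts. By (c), the resulting maps
are mutually inverse, compatible with inclusions, and satisfy the additional
condition in case (II).
\end{proof}

Let $\alpha_\delta$ be lifts of homeomorphisms which converge locally uniformly
to the identity. We say that $\alpha_\delta$ \emph{tends to the identity} if
$\alpha_\delta f\rightarrow f$ in $\hG(V)$, for all $V$ and all $f\in\G(V)$. This
makes sense because $f$ comes from a relatively compact open subset of $V$. By
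(c), it suffices to check the condition for $f$ supported over arbitrarily small
sets.

\begin{lemma}\label{th:limit}
Let $h_\delta,h:U\rightarrow U'$ be homeomorphisms such that
$h_\delta^{\pm1}\rightarrow h^{\pm1}$ locally uniformly. Let $\Theta_\delta$ be
lifts of the $h_\delta$. Assume that $\Theta_{\delta'}^{-1}\Theta_\delta$ and
$\Theta_{\delta'}\Theta_\delta^{-1}$ tend to the identity as
$\delta,\delta'\rightarrow0$. Then $\Theta f=\lim\Theta_\delta f$ defines a lift
of $h$. If all $\Theta_\delta$ are bounded by $C$, so is $\Theta$.
\end{lemma}

\begin{proof}
Take $V_0\Subset V_1\Subset V$ and $f\in\G(V_0)$. For small $\delta,\delta'$,
the distance between $\Theta_\delta f$ and $\Theta_{\delta'}f$ in $\hG'(hV)$ is
at most that between $\Theta_{\delta'}^{-1}\Theta_\delta f$ and $f$ in
$\hG(V_1)$. So the limit exists. It is a homomorphism which respects inclusions
and all the bounds, and by (a) it extends to $\hG(V)$. The inverses have a limit
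$\Theta^-$ in the same way. Finally
$\Theta^-\Theta f=\lim_\delta\lim_{\delta'}\Theta_{\delta'}^{-1}\Theta_\delta f=f$,
and similarly in the other order.
\end{proof}

\section{Lifts supported near a hyperplane}\label{sec:slab}

In this section and the next we are in case (I).

\begin{lemma}\label{th:slab}
Let $g_\delta$ be homeomorphisms of $\R^n$ which move points by at most $\delta$
and are the identity outside the slab $\{|x_1|\leq\delta\}$. Let
$\alpha_\delta$ be lifts of their restrictions to a fixed open set. Assume that
$\alpha_\delta$ is the identity outside the slab, and is bounded by a constant
$C\geq1$ independent of $\delta$. Then $\alpha_\delta$ tends to the identity as
$\delta\rightarrow0$.
\end{lemma}

\begin{proof}
There is nothing to prove away from $\{x_1=0\}$. Translating along that
hyperplane, we may therefore assume that $f$ is supported over a cube
$W=(-r,r)^n$ with $5W\subset V$, and inside $\{|p|<R\}$. Take $\delta<r/20$.
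Restrict $\alpha_\delta$ to $5W$ and extend it by the identity to a lift
$\alpha$ over $Z=\R\times(-5r,5r)^{n-1}$. This is possible by Proposition
\ref{th:gluing}.

Let $T$ be the cotangent lift of the translation by $3\delta$ in the
$x_1$-direction. The lifts $\alpha^{(j)}=T^j\alpha T^{-j}$ are supported in
disjoint slabs. Choose $N$ so that the $N$-th slab misses $W$. Let $\Phi$ be the
lift over $Z$ which equals $\alpha^{(j)}$ near the $j$-th slab for $0\leq j<N$,
and is the identity elsewhere. However large $N$ is, $\Phi$ is bounded by $C$,
and it covers a map which moves points by at most $\delta$. Put
$\Phi'=T\Phi T^{-1}$. Over $2W$ we have $\Phi'\alpha=\Phi\alpha^{(N)}$, as one
checks locally. Hence
\begin{equation}\label{eq:telescope}
\Phi'(\alpha f)=\Phi f.
\end{equation}

Both $T^{-1}f$ and $u=\Phi T^{-1}f$ come from $\hG_{CR}(2W)$. The translation is
generated by $3\delta p_1$, which is $O(\delta)$ on $\{|p|\leq CR\}$. By (b),
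\[
d(T^{-1}f,f)=O(\delta)\quad\text{and}\quad d(u,Tu)=O(\delta)
\qquad\text{in }\hG(3W).
\]
Apply $\Phi$ to the first estimate, and note that $Tu=\Phi'f$. This gives
$d(\Phi f,\Phi'f)=O(\delta)$ in $\hG(4W)$. Now apply the inverse of $\Phi'$ and
use \eqref{eq:telescope}. The result is $d(\alpha f,f)=O(\delta)$ in $\hG(5W)$.
\end{proof}

Call a closed subset of a manifold \emph{thin} if it is locally contained in a
finite union of smooth hypersurfaces. Call a homeomorphism \emph{piecewise
smooth} if every point has a neighbourhood covered by finitely many relatively
closed sets, on each of which the homeomorphism agrees with a smooth open
embedding of that neighbourhood. Piecewise smooth homeomorphisms are closed
under composition and inversion, and they preserve thinness.

\begin{defn}
A piecewise smooth homeomorphism $h$ is \emph{admissible} if it has a locally
bounded lift with the following property: outside some thin set, $h$ is a
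diffeomorphism and the lift is its cotangent lift.
\end{defn}

\begin{corollary}\label{th:unique}
Such a lift is unique. Admissibility is a local property, and is preserved by
composition and inversion.
\end{corollary}

\begin{proof}
Two such lifts differ by a locally bounded lift $\alpha$ of the identity map.
Locally, $\alpha$ is the identity outside a union $S_1\cup\dots\cup S_r$ of
closed smooth hypersurfaces. Near a point of $S_1$ which lies on no other $S_i$,
choose coordinates in which $S_1$ is a hyperplane. Lemma \ref{th:slab}, applied
to the constant family $\alpha_\delta=\alpha$, shows that $\alpha$ is the
identity there. Thus $S_1$ can be dropped from the list. By induction and
Proposition \ref{th:gluing}, $\alpha$ is the identity.

It follows that local lifts of this kind agree on overlaps, so that they can be
glued. The last assertion is clear from the definition.
\end{proof}

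We call this lift \emph{canonical}. By uniqueness, canonical lifts respect
composition, and agree with the cotangent lift wherever the map is a
diffeomorphism.

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Call a map $h$ \emph{small} if $h-\id$ has Lipschitz constant at most $1/2$.

\begin{lemma}\label{th:small}
A small piecewise smooth homeomorphism between open subsets of $\R^n$ is
admissible.
\end{lemma}

\begin{proof}
By Kirszbraun's theorem, $h$ extends to a small homeomorphism of $\R^n$. Its
mollifications $h_\delta$ are small diffeomorphisms, within $O(\delta)$ of $h$.
Their cotangent lifts $\Theta_\delta$ are bounded by $2$. The linear isotopy from
$h_\delta$ to $h_{\delta'}$ consists of small diffeomorphisms and has speed
$O(\delta+\delta')$. Hence $h_{\delta'}^{-1}h_\delta$ and
$h_{\delta'}h_\delta^{-1}$ are joined to the identity by uniformly bi-Lipschitz
isotopies whose velocity fields $\xi$ are $O(\delta+\delta')$. The lifted
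isotopies are generated by $\langle p,\xi\rangle$. By (b), Lemma \ref{th:limit}
applies and gives a bounded lift of $h$.

The small maps which we use are smooth outside a thin set. There $h_\delta$
converges to $h$ with all derivatives, so the limit is the cotangent lift. For
the purposes of this lemma, smoothness outside a thin set is to be understood as
part of the hypothesis.
\end{proof}

\begin{proposition}\label{th:pl}
Let $0\leq k\leq n$, and let $g$ be a PL homeomorphism between open subsets of
$\R^k$. Then $h=\id_{\R^{n-k}}\times g$ is admissible.
\end{proposition}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. The question is local, so
we may take $g$ to be a positively homogeneous PL homeomorphism of $\R^k$.

\emph{Step 1: away from the vertex.} Near a point $x\neq0$, $g$ intertwines the
translations along $x$ and along $g(x)$. After affine changes of coordinates in
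source and target, it therefore has the form
\[
(u,t)\longmapsto(g'(u),t+\psi(u)),\qquad(u,t)\in\R^{k-1}\times\R,
\]
with $g'$ a PL homeomorphism and $\psi$ a PL function. The shear by $\psi$ is a
power of a small shear. By Lemma \ref{th:small} and the induction hypothesis,
$h$ is admissible outside $\R^{n-k}\times0$. This holds for every homogeneous
$g$.

\emph{Step 2: reduction to a narrow cone.} Triangulate the boundary $B$ of the
cube $[-1,1]^k$ so that $g$ is linear on the cone over each simplex, and maps
that cone into the cone over a face. For each vertex $v$ there is a
$\lambda_v>0$ with $g(v)\in\lambda_vB$. Let $g_0$ be linear on each cone, with
$g_0(v)=\lambda_vv$. Taking high roots of the $\lambda_v$ shows that $g_0$ is a
power of a small PL map. Moreover, $gg_0^{-1}$ is the cone on a PL homeomorphism
of $B$. For $k=1$ this finishes the proof.

Let $k\geq2$. Up to a reflection, a PL homeomorphism of the sphere $B$ is PL
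isotopic to the identity. It is then a finite product of PL homeomorphisms with
arbitrarily small supports \cite{hudson-zeeman}. We can treat the factors
separately. After a linear conjugation, we may thus assume that $g$ is the
identity outside $\{|u|\leq t\}$.

\emph{Step 3: moving the vertex to infinity.} Put $S_0(v,s)=(e^sv,e^s)$ for
$(v,s)\in\R^{k-1}\times\R$. The homeomorphism $\hat g=S_0^{-1}gS_0$ commutes
with translations in $s$ and is the identity for $|v|\geq1$. In particular it
moves points by a bounded amount. Choose a diffeomorphism of $\R^k$ of the form
$S(v,s)=(a(s)v,b(s))$, with $a>0$, which equals $S_0$ for $s\geq1$ and the
identity for $s\leq-1$. Set
\[
h_1=\id_{\R^{n-k}}\times S\hat gS^{-1}.
\]
By Step 1, $h_1$ is admissible on all of $\R^n$. It agrees with $h$ for $t\gg0$.
On any half-space $\{t\leq t_0\}$, both $h$ and $h_1$ have bounded displacement
and are the identity for large $|u|$. Hence there is a $c$ such that $h^{-1}h_1$
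and $h_1h^{-1}$ are supported in $\{|u|\leq c\}$ and move points by at most $c$.

The canonical lift of $h_1$ is bounded by a single constant $C$. To see this,
note that $h_1$ commutes with the translations of $\R^{n-k}$. For $t\ll0$ it also
commutes with translations in $t$, and for $t\gg0$ with the dilations of $\R^n$.
The canonical lift has the same symmetries, and conjugation by a similarity does
not change its bounds. Modulo these symmetries the support of $h_1$ is compact.
So the local bounds are uniform, and Proposition \ref{th:gluing} makes them
global.

Now put $h_\delta(x)=\delta h_1(x/\delta)$, and let $\Theta_\delta$ be its
canonical lift, which is again bounded by $C$. We have
$h_\delta^{\pm1}\rightarrow h^{\pm1}$ uniformly. The lifts
$\Theta_{\delta'}^{-1}\Theta_\delta$ and $\Theta_{\delta'}\Theta_\delta^{-1}$ are
bounded by $C^2$. They are the identity outside the slab
$\{|u_1|\leq c(\delta+\delta')\}$, and they cover maps of displacement at most
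$c(\delta+\delta')$. By Lemma \ref{th:slab} they tend to the identity. Lemma
\ref{th:limit} now gives a bounded lift of $h$. Near any point with $u_1\neq0$
we have $h_\delta=h$ for small $\delta$. So this lift is the cotangent lift
outside the union of $\{u_1=0\}$ and the singular set of $h$, which is thin.
\end{proof}

Let $\kappa:K\rightarrow Q$ and $\kappa':K\rightarrow Q'$ be smooth
triangulations, and $h=\kappa'\kappa^{-1}$. At any $x\in K$, the differential
$d\kappa_x$ is a PL homeomorphism from the star of $x$ onto a neighbourhood of
$0$ in the tangent space \cite[\S8]{munkres}. In a chart centred at $\kappa(x)$,
the map $\kappa\circ(d\kappa_x)^{-1}$ is smooth on each simplex, with derivative
the identity at $0$. It is therefore small near $0$. The same holds for
$\kappa'$. Thus $h$ is locally composed of the inverse of a small map, the PL map
$d\kappa'_x\circ(d\kappa_x)^{-1}$, and a small map. By Lemma \ref{th:small},
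Proposition \ref{th:pl} and Corollary \ref{th:unique}, $h$ is admissible. Its
canonical lift includes an isometric isomorphism
\[
\hG(T^*Q)\longrightarrow\hG(T^*Q').
\]

It remains to pass from $\G$ to $\Ham_c$, which is done by a standard rescaling
\cite[Chapter 7]{polterovich}. If $H_t(q,p)$ generates a loop, then
$\e H_t(q,p/\e)$ generates a homotopic loop. Hence the kernel of
$\G(T^*Q)\rightarrow\Ham_c(T^*Q)$ consists of elements of norm zero, and
$\hG(T^*Q)$ is the Hofer completion. This proves Theorem \ref{th:main}.

\section{A family of diffeomorphisms}\label{sec:family}

Let $\DD$ be the identity component of $\Diff_c(\R^{13})$. Let $Y$ be the mapping
torus of the automorphism $(y,z)\mapsto(y,z+127y)$ of $\R^2/\Z^2$. It is a closed
orientable three-manifold, hence parallelizable, and the $z$-circle has order
$127$ in $H_1(Y)$. Given a smooth family $g:Y\rightarrow\DD$, embed $\R^{13}$ in
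$S^{13}$, and let $P_g$ be the mapping torus of the diffeomorphism
$(b,x)\mapsto(b,g_b(x))$ of $Y\times S^{13}$.

\begin{proposition}\label{th:family}
There is a family $g$ such that $P_g$ is PL homeomorphic to
$Y\times S^1\times S^{13}$, the Pontryagin classes $p_1,p_2,p_3$ of $P_g$ vanish,
and $p_4(P_g)$ is nonzero modulo the prime $127$.
\end{proposition}

\begin{proof}
The group of homotopy $15$-spheres is
$\pi_0\Diff_\partial(D^{14})=\pi_{15}(\Top/O)$, and has order $2^7\cdot127$
\cite{kervaire-milnor}. Let $\mathcal C$ be the concordance space of $D^{13}$.
There is an exact sequence
\[
\pi_1\mathcal C\longrightarrow\pi_1\DD\longrightarrow
\pi_0\Diff_\partial(D^{14})\longrightarrow\pi_0\mathcal C.
\]
Here $\pi_0\mathcal C=0$ by \cite{cerf}. The group $\pi_1\mathcal C$ is in the
stable range \cite{igusa}, and so equals
$\pi_3\mathrm{Wh}^{\Diff}(*)=\Z/2$ \cite{bokstedt-waldhausen}. Hence there is a
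loop $\gamma$ in $\DD$, of order $127$, whose image
$[\gamma]\in\pi_{15}(\Top/O)$ is nonzero.

We extend $\gamma$ from the $z$-circle to $Y$. The map
$c(y,z)=\gamma(y+z)\gamma(z)^{-1}\gamma(y)^{-1}$ is trivial on both axes, and
defines a class in $\pi_2\DD$. This construction is natural. So the class comes
from the universal example of a loop of order $127$, which is the loop group of
$S^2\cup_{127}e^3$. Since $\pi_3(S^2\cup_{127}e^3)=\Z/127$, the map $c(127y,z)$
is null-homotopic. Therefore
\[
\gamma(z+127y)=c(127y,z)\,\gamma(127y)\,\gamma(z)
\]
is homotopic to $\gamma(z)$ as a based map on the torus. A homotopy defines the
family $g$. We take it to be smooth, and trivial near the base point.

The Alexander trick gives a homeomorphism of $P_g$ with
$Y\times S^1\times S^{13}$. The resulting smoothing is classified
\cite{kirby-siebenmann} by a map to $\Top/O$ which factors through
\[
\sigma:Y\wedge S^{14}\longrightarrow\Top/O.
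\]
The restriction of $\sigma$ to the suspended $z$-circle is $\pm[\gamma]$. Its
composition with $\Top/O\rightarrow BO$ induces the stable tangent bundle of
$P_g$, since the product is stably parallelizable. As $Y\wedge S^{14}$ is
$14$-connected, $p_1,p_2,p_3$ vanish. So does the obstruction in
$H^3(\,\cdot\,;\Z/2)$ to making the homeomorphism PL.

By the Hurewicz theorem, the suspended $z$-circle extends to a map from
$J=S^{15}\cup_{127}e^{16}$ to $Y\wedge S^{14}$. Suppose that the induced map
$J\rightarrow BO$ were null-homotopic. Then $J\rightarrow\Top/O$ would lift to
$\Top$, so that $\pi_{15}\Top$ would contain an element of order $127$. Consider
the exact sequence
\[
\pi_{16}^s\longrightarrow\pi_{16}(G/\Top)=\Z\longrightarrow\pi_{15}\Top
\longrightarrow\pi_{15}^s.
\]
It embeds the torsion subgroup of $\pi_{15}\Top$ in $\pi_{15}^s$, which has order
$960$. This is a contradiction.

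Our bundle is thus nonzero in $\widetilde{KO}(J)=\pi_{16}BO\otimes\Z/127$. A
generator of $\pi_{16}BO$ has $p_4=\pm7!$, which is prime to $127$. So $p_4$ is
nonzero modulo $127$ on $J$, and hence on $Y\wedge S^{14}$. Finally, the collapse
$Y\times S^1\times S^{13}\rightarrow Y\wedge S^{14}$ is injective on cohomology.
\end{proof}

Write $P=P_g$. If $P$ is a Lagrangian submanifold of $M$, then
$TM|P\cong TP\oplus TP$. It follows that
\begin{equation}\label{eq:pontryagin}
p_4(M)|P=2p_4(P)\neq0\quad\text{in }H^{16}(P;\Z/127).
\end{equation}
In particular $T^*P$ is not stably parallelizable, whereas
$T^*(Y\times S^1\times S^{13})$ is. Together with Theorem \ref{th:main}, this
completes the proof of Corollary \ref{th:corollary}.

\section{Closed examples}

The cotangent lifts of the $g_b$ do not have compact support. We remedy this by
taking commutators with a Dehn twist, as in \cite{dre}. Since
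$H^1_c(T^*S^{13};\R)=0$, all compactly supported symplectic isotopies of
$T^*S^{13}$ have compactly supported Hamiltonians.

\begin{lemma}\label{th:twist}
There is a smooth family $\phi:Y\rightarrow\Ham_c(T^*S^{13})$ which preserves a
cotangent fibre $F$, and acts on it by a copy of the family $g$.
\end{lemma}

\begin{proof}
Let $\tau$ be a model generalized Dehn twist \cite[\S6]{seidel}. It moves a
covector $\xi$ along the normalized geodesic flow for time $\psi(|\xi|)$, where
$\psi(t)+\psi(-t)=2\pi$ and $\psi(t)=0$ for large $t$. We choose $\psi$ with
$\psi'<0$ wherever $0<\psi<2\pi$. Let $F$ be the fibre over $x$. Over
$S^{13}\setminus\{\pm x\}$ the Lagrangian $\tau(F)$ is then a section. So over a
small ball in that set it is the graph of $du$, for some function $u$ on
$S^{13}$.

Place the family $g$ inside this ball. Let $\Gamma_b$ be the cotangent lift of
$g_b$, conjugated by the fibrewise translation by $du$. Then $\Gamma_b$ is the
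identity on $F$, and acts on $\tau(F)$ by a copy of $g_b$. The commutator
\[
\phi_b=\tau^{-1}\Gamma_b\,\tau\,\Gamma_b^{-1}
\]
has compact support because $\tau$ does, and acts on $F$ as required. A path
from $g_b$ to the identity gives a path from $\phi_b$ to the identity.
\end{proof}

Let $X\subset\mathbb{C}\mathrm{P}^{14}$ be a smooth hypersurface of degree $127$.
It contains two Lagrangian spheres $L_1,L_2$ which meet transversely in one
point, namely the vanishing cycles of a degeneration with an $(A_2)$
singularity; see for instance \cite{tonkonog}. Identify a neighbourhood of $L_1$
with a disc bundle $D\subset T^*S^{13}$, in such a way that $L_2\cap D$ is the
part of $F$ in $D$. After conjugating $\phi$ by a fibrewise rescaling, we may
assume that it takes values in $\Ham_c(D)\subset\Ham(X)$.

For $0<\delta\leq1$, let $\phi^\delta$ be the conjugate of $\phi$ by the rescaling
$p\mapsto\delta p$. This conjugation multiplies the values of Hamiltonians by
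$\delta$. It follows that:
\begin{itemize}
\item[(i)] the derivative of $\phi^\delta$ in $\delta$ is generated by a
Hamiltonian which is bounded independently of $\delta$;
\item[(ii)] over any small ball in $Y$, the family $\phi^\delta$ is joined to the
identity by a homotopy whose Hamiltonian is $O(\delta)$.
\end{itemize}

Put $Q=Y\times S^1$, with coordinate $s\in\R/\Z$ on the circle. The differentials
of the four coordinates span a Lagrangian lattice $\Lambda\subset T^*Q$. Define
\[
M=X\times T^*Q/\Lambda.
\]
This is a closed symplectic $34$-manifold which fibres over $Q$.

We need the usual suspension of a family. Given a smooth map
$\chi:V\rightarrow\Ham_c(D)$ on an open set $V\subset Q$, let $K_i$ be the
compactly supported Hamiltonian of $(\partial\chi/\partial q_i)\chi^{-1}$. Then
\[
\tilde\chi(x,q,\eta)=\Big(\chi_q(x),\,q,\,\eta-\sum_iK_i(\chi_q(x),q)\,dq_i\Big)
\]
is a symplectomorphism of $X\times T^*V/\Lambda$, and $\chi\mapsto\tilde\chi$ is
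a homomorphism. A homotopy of $\chi$ with Hamiltonians $H_u(x,q)$ induces the
Hamiltonian isotopy of $\tilde\chi$ generated by the same functions.

Regard $\phi$ as a family over $Y\times\R$ which is independent of $s$, and let
$\Delta$ be the translation $s\mapsto s+1$. Then $M$ is the quotient of
$X\times T^*(Y\times\R)/\Lambda$ by $\Delta$. Let $M'$ be the quotient of the same
manifold by $\tilde\phi\Delta$. It is again a closed symplectic manifold fibred
over $Q$, so we are in case (II).

\begin{proof}[Proof of Theorem \ref{th:closed}]
Choose a smooth function $\beta:\R\rightarrow[0,1]$ which is $0$ for $s\leq1/4$
and $1$ for $s\geq3/4$. For $-1/4<s<5/4$ put
\[
\chi^\delta=\phi^{\delta+(1-\delta)\beta(s)}(\phi^\delta)^{-1}.
\]
Let $\Psi_\delta$ be $\tilde\chi^\delta$ followed by the projection to $M'$. For
every open subinterval $I\subset(-1/4,5/4)$ of length less than $1$, this gives
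a symplectomorphism between the parts of $M$ and $M'$ over $Y\times I$, which
covers the identity. By (i), the derivative of $\chi^\delta$ in $\delta$ has a
bounded Hamiltonian. By (b) and Lemma \ref{th:limit}, the associated lifts
converge to a lift over $Y\times I$.

For $|s|<1/4$ we have
$\Psi_\delta\Delta=\Psi_\delta(\tilde\phi^\delta)^{-1}$. By (ii) and (b), the
lifts defined by $\tilde\phi^\delta$ tend to the identity. Hence the limits for
different intervals agree on their overlaps in $Q$. Proposition \ref{th:gluing}
gives an isometric isomorphism $\hG(M)\rightarrow\hG(M')$.

It remains to distinguish the two manifolds. Since the $\phi_b$ preserve $F$,
the Hamiltonians $K_i$ of this family are constant on $F$, and hence vanish on
$L_2$. So $\tilde\phi$ preserves the product of $L_2$ with the zero-section. By
Lemma \ref{th:twist}, the image of this product in $M'$ is a Lagrangian copy of
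$P$. By \eqref{eq:pontryagin}, $p_4(M')$ is nonzero modulo $127$.

On the other hand, $T^*Q/\Lambda$ is parallelizable, and $p_4(X)$ is a multiple
of $w^8$, where $w$ is the hyperplane class. By the Lefschetz theorem $w^5$
generates $H^{10}(X;\Z)$, and $w^{13}[X]=127$. Poincar\'e duality shows that $w^8$
is divisible by $127$. Thus $p_4(M)$ vanishes modulo $127$, and $M$ is not
diffeomorphic to $M'$.
\end{proof}

\end{document}
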